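\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mg}{\mathbf{g}}
\newcommand{\mk}{\mathbf{k}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\mt}{\mathbf{t}}
\newcommand{\mx}{\mathbf{x}}
\newcommand{\my}{\mathbf{y}}
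\newcommand{\mxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\lt}{lt}

\begin{document}

\title{Failure of the quantum Gelfand--Kirillov conjecture outside type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center} {\bf Introduction} \end{center}

\smallskip

Let $\g$ be a complex simple Lie algebra and let $q$ be a scalar which is not a root of unity. The quantum Gelfand--Kirillov conjecture \cite[II.10.4]{BG} predicts that the division ring of fractions of $U_q(\g)$ is that of a quantum torus over some field. In type $A$ this was proved by Fauquant-Millet \cite{FM} and by Futorny and Hartwig \cite{FH}. We show that it is false in every other type (Theorem \ref{main}). It fails for every such $q$ and every lattice between the root and weight lattices, and it still fails after tensoring with a quantum torus. It also fails for all the multi-parameter doubles $D_{q,p}(\g)$ of Hodges, Levasseur and Toro \cite{HLT}.

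The conjecture holds for the quantized enveloping algebras of nilpotent and Borel subalgebras and for quantized function algebras \cite{AD,IM,J2,Cal,Cau}. Its classical ancestor \cite{GK} was disproved in \cite{AOV}, and Premet \cite{Pr} disproved it for simple Lie algebras of types $B_n$ ($n\ge 3$), $D_n$, $E_n$ and $F_4$. Premet shows that the conjecture would make the generic adjoint orbit rational, which by \cite{CKPR} it is not. That obstruction vanishes in types $C_n$ (including $B_2$) and $G_2$. In the quantum case there is a second obstruction, which comes from Langlands duality and applies to all the non-simply laced types.

The first section shows that a quantum torus inside a graded division ring can be replaced by one with homogeneous generators. It follows that the conjecture is insensitive to twisting by a cocycle, so that we need only treat the simply connected one-parameter algebra $U$. In section 2 we extend the center of $\Fract U$ by a Galois extension with group the Weyl group $W$. The resulting division ring is identified with that of a Heisenberg algebra $H$.

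In section 3 we specialize $q$ to a root of unity of order divisible by $48$. The algebra $H$ becomes finite over its center, and the center is described by a conjugacy class of the dual group. We then compute two class groups. The ordinary one is the weight lattice $\bP^*$ of the dual group. The other is defined by reduced norms and is the weight lattice $\bP$ of $\g$.

The main theorem is proved in section 4. If the conjecture held, the pair $\bP^*\subset\bP$ would have a resolution by permutation modules for $W$. A cohomology class of order four excludes this when the Dynkin diagram has a branch point. When the diagram has a multiple edge, a count of orbits would show that $2$ or $3$ is the square of a rational number.

The idea of specializing to an algebra finite over its center is taken from \cite{AOV,Pr}, and the use of the $W$-lattice $\bP$ and of a subdiagram $D_4$ from \cite{CKPR}. The identity in section 2 is a quantum form of the Grothendieck--Springer resolution; see \cite{SS} for a closely related model of the extended division ring. The link between centers at roots of unity and conjugacy classes is due to De Concini, Kac and Procesi \cite{DKP}, and to Tanisaki \cite{Ta} for even order. We derive what we need of it directly, because an algebraic $q$ can only be specialized to a root of unity in positive characteristic.

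\bigskip

\section{Quantum Rational Division Rings}

\subsection{Notation}
Throughout, $\K$ is a field of characteristic zero and $q\in\K^*$ is not a root of unity. The Lie algebra $\g$ is semi-simple, with simple roots $\alpha_1,\dots,\alpha_n$, fundamental weights $\varpi_i$ and $N$ positive roots. Write $(\alpha,\alpha)=2d_\alpha$, with $d_\alpha=1$ for the short roots of each simple factor, and put $q_\alpha=q^{d_\alpha}$. An index $i$ stands for $\alpha_i$.

For a lattice $\bL$ between the root lattice $\bQ$ and the weight lattice $\bP$, let $U_{q,\bL}(\g)$ be the algebra generated by $e_i$, $f_i$ and $k_\lambda$ ($\lambda\in\bL$), with the conventions of \cite[\S 3.1]{HLT} and \cite{Ja}. Thus
$$\Delta(e_i)=e_i\otimes1+k_{\alpha_i}\otimes e_i,\qquad \Delta(f_i)=f_i\otimes k_{-\alpha_i}+1\otimes f_i .$$
Set $U=U_{q,\bP}(\g)$. The double $D_q(\g)$ is graded by $\bL\times\bL$, and $D_{q,p}(\g)$ is obtained by twisting its product by a $2$-cocycle on this group \cite[\S\S 3.2, 3.4]{HLT}. All these algebras are noetherian domains.

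Let $e_\alpha,f_\alpha$ be Lusztig's root vectors. The canonical element of the pairing $\langle\ ,\ \rangle$ of \cite[6.12]{Ja} is $\Theta=\sum_\beta\Theta_\beta$, with $\Theta_\beta\in U^-_{-\beta}\otimes U^+_\beta$. By \cite[8.30, 7.4]{Ja},
\begin{gather}
\Theta=\prod_{\alpha>0}\ \sum_{m\ge0}(-1)^mq_\alpha^{-m(m-1)/2}\,\frac{(q_\alpha-q_\alpha^{-1})^m}{[m]_{q_\alpha}!}\,f_\alpha^m\otimes e_\alpha^m, \label{theta}\\
(\Delta\otimes1)\Theta=\Theta_{23}\sum_\beta(1\otimes k_{-\beta}\otimes1)(\Theta_\beta)_{13}. \label{coprod}
\end{gather}
Let $V(\lambda)$ be the simple module of dominant highest weight $\lambda$, and put $C(\mu)=(\mu,\mu+2\rho)$. Apply $S\otimes1$ to $\Theta$ and multiply the two factors. The resulting operator $\Omega$ acts on $V(\lambda)_\mu$ by $q^{C(\lambda)-C(\mu)}$ \cite[6.1]{Lu}.

\subsection{Charts}

\begin{defn}
Let $D$ be a division $\K$-algebra and $F\supset\K$ a central subfield. A {\em chart} of $D$ over $F$ is a subgroup $\cG$ of $D^*$, containing $F^*$, such that:
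\begin{enumerate}
\item $\cG/F^*$ is finitely generated and the commutators of $\cG$ lie in $\K^*$;
\item representatives of $\cG/F^*$ are linearly independent over $F$;
\item $D$ is the ring of fractions of the span of $\cG$.
\end{enumerate}
We call $D$ {\em quantum rational} if it has a chart.
\end{defn}

A quantum torus over $F$ has generators $z_1^{\pm1},\dots,z_m^{\pm1}$ and relations $z_iz_j=q_{ij}z_jz_i$ with $q_{ij}\in\K^*$. Its monomials form a chart of its ring of fractions. The conjecture therefore asserts in particular that $\Fract U_{q,\bL}(\g)$ is quantum rational.

If $A$ is a graded noetherian domain, the {\em homogeneous} elements of $\Fract A$ are the quotients of homogeneous elements of $A$. We call a non-zero homogeneous element {\em diagonal} if conjugation by it multiplies the homogeneous elements of each degree by a scalar in $\K^*$.

\begin{lem}\label{homog}
Let $A$ be a noetherian domain graded by a free abelian group of finite rank, and suppose that $D=\Fract A$ is quantum rational. Then $D$ has a chart, over the field of central elements of degree zero, which consists of homogeneous elements and contains all the diagonal elements.
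\end{lem}

\begin{proof}
Let $K$ be the center of $D$ and $\cG$ a chart. Representatives $z$ of $K^*\cG/K^*$ transform by distinct characters under conjugation by $\cG$. They are therefore linearly independent over $K$, and we may assume that $\cG$ is a chart over $K$.

Order the grading group. Taking the component of lowest degree extends to a homomorphism $\lt$ from $D^*$ to the group of non-zero homogeneous elements. Put $\cG'=\lt(\cG)$. The group $\lt(K^*)$ consists of the non-zero homogeneous central elements. The $\lt(z)$ have the same commutators as the $z$, so they too are independent over $K$. Hence the lowest terms in a sum $a=\sum c_zz$ with $c_z\in K$ cannot cancel, and $\lt(a)$ lies in the span of $\cG'$. A homogeneous element $ab^{-1}$ equals $\lt(a)\lt(b)^{-1}$. It follows that $\cG'$ is a chart over the stated field.

The algebra $\T=K\cG'$ is simple, because its commutator pairing is non-degenerate. A diagonal element $h$ normalizes $\T$, so $\{a\in\T \mid ha\in\T\}$ is a non-zero ideal and $h\in\T$. Since $h$ is an eigenvector for conjugation by $\cG'$, it is a $K$-multiple of a single $\lt(z)$. Being homogeneous, it lies in $\cG'$.
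\end{proof}

\begin{prop}\label{reduce}
Let $A$ be $D_{q,p}(\g)$, or the tensor product of $U_{q,\bL}(\g)$ with a quantum torus over $\K$ of rank $\ge0$. If $\Fract A$ is quantum rational, then $\Fract U$ is quantum rational after $\K$ is replaced by a purely transcendental extension.
\end{prop}

\begin{proof}
A homogeneous chart remains a chart when the product is twisted by a $2$-cocycle on the grading group. By Lemma \ref{homog} we may thus assume that $A$ is $U_{q,\bL}(\g)\otimes\K[\Z^s]$ or $D_q(\g)$.

In both cases $A$ embeds in $A'=U\otimes\K[\Z^s]$. For $D_q(\g)$ take $\Z^s=\bL$, write $z_\lambda$ for the basis of $\K[\bL]$, and send the generators $s_\lambda,t_\lambda,e_i,f_i$ of \cite[\S 3.2]{HLT} to $k_\lambda z_\lambda$, $k_\lambda z_{-\lambda}$, $e_iz_{\alpha_i}$, $f_i$. Let $\Lambda'$ be the group of all $k_\mu z_\lambda$ and put $\Lambda=\Lambda'\cap A$. Then $\Lambda'/\Lambda$ is finite and $A'=\bigoplus_{h\in\Lambda'/\Lambda}Ah$.

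Apply Lemma \ref{homog} to the $\bQ$-grading of $A$. We obtain a homogeneous chart $\cG\supset\Lambda$, and $\cG\Lambda'$ is a chart of $\Fract A'$. By the lemma again, $\Fract A'$ has a chart over a field containing $\Fract\K[\Z^s]$.
\end{proof}

\bigskip

\section{The Heisenberg Algebra}

\subsection{Operators on the universal Verma module}\label{heis}
Let $M=U^-\otimes\K[\xi^\mu\,;\,\mu\in\bP]$ be the universal Verma module, on which $U$ acts faithfully. The element $k_\mu$ acts on $U^-_{-\beta}$ as $q^{-(\mu,\beta)}\xi^\mu$. Set
$$t^\mu=q^{-(2\rho,\mu)}\xi^{-2\mu},\qquad \cK=\K(t^\mu\,;\,\mu\in\bP),\qquad w(t^\mu)=t^{w\mu}\quad(w\in W).$$
The Harish-Chandra isomorphism identifies the center of $U$ with $\K[t^\mu]^W$ \cite[7.1.17]{J1}.

For $f\in U^-_{-\beta}$ and $e\in U^+_\beta$, define $\K[\xi^\mu]$-linear operators on $M$ by
$$x(f)u=\xi^{-\beta}uf,\qquad y(e)u=q^{-(\beta,\beta)/2}\,k_\beta\sum u_{(1)}\langle u_{(2)},e\rangle\qquad(u\in U^-).$$
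Both $x$ and $y$ are anti-homomorphisms. The operators $x_i=x(f_i)$ and $y_i=y(e_i)$ satisfy
\begin{equation}\label{boson}
y_ix_j-q^{-(\alpha_i,\alpha_j)}x_jy_i=\delta_{ij}(1-q_i^2)^{-1}.
\end{equation}
They generate Kashiwara's boson algebra $B$ \cite{Ka}, which is $x(U^-)\otimes y(U^+)$ as a vector space. Let $H=\bigoplus_{\mu\in\bP}Bk_\mu$ be the algebra generated by $B$ and the $k_\mu$.

The ordered monomials in the $x(f_\alpha)$, $y(e_\alpha)$ and $k_\mu$ form a basis of $H$. Order them as in \cite[1.7]{DK}, comparing the exponents $\mu$ last. By \eqref{boson} and the straightening rule for root vectors, leading monomials multiply as in a quantum torus of rank $2N+n$ whose parameters are powers of $q$. Choosing suitable degrees, we also obtain an $\mathbb N$-filtration of $H$ with degree zero part $\K[k_\mu]$. Its graded ring is a skew polynomial ring over $\K[k_\mu]$ in $2N$ variables that commute up to powers of $q$.

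\subsection{A matrix identity}
Let $V=V(\lambda)$ and let $\pr_\mu$ be the projection onto $V_\mu$. We use the following matrices, whose entries are operators on $M$:
\begin{gather*}
\mk=\sum_\mu k_\mu\otimes\pr_\mu,\qquad \mg=\mk^{-1}\,\Theta\,\mk^{-1}\,\Theta_{21},\qquad
\mt=\sum_\mu q^{C(\lambda)-(\mu,\mu)}\,t^\mu\otimes\pr_\mu,\\
\my=\sum_\beta q^{(\beta,\beta)/2}\,(y\otimes1)\big((\Theta_\beta)_{21}\big),\qquad
\mx=\sum_\beta q^{-(2\rho,\beta)}\,(x\otimes1)(\Theta_\beta)\,(1\otimes k_{-\beta}).
\end{gather*}
The entries of $\mg$ lie in $U$. The matrices $\my$ and $\mx$ have entries in $B$ and are lower and upper unitriangular respectively.

\begin{prop}\label{identity}
We have $\mg=\my\,\mx\,\mt\,\my^{-1}$.
\end{prop}

\begin{proof}
Put $\mxi=\sum\xi^\mu\otimes\pr_\mu$. Define a $\K[\xi^\mu]$-linear operator on $M\otimes V$ by $\Psi(u\otimes v)=\Delta(u)(1\otimes v)$ for $u\in U^-$. Its inverse is $u\otimes v\mapsto\sum u_{(1)}\otimes S(u_{(2)})v$. Expand the second factor of $\Delta(u)$ in the dual bases that define $\Theta$. Comparing powers of $q$ gives $\mk^{-1}\Psi=\my\mxi^{-1}$.

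The matrix $\mm=\mk\mg\mk^{-1}$ is the square of the braiding, so it commutes with $\Delta(U^-)$. Hence $\Psi^{-1}\mm\Psi$ commutes with left multiplication by $U^-$ and is determined by its values on $1\otimes V$. For $v\in V_\mu$ we have $\mm(1\otimes v)=\xi^{-2\mu}\Theta(1\otimes v)$. By \eqref{coprod},
$$\Psi^{-1}\mm\Psi(1\otimes v)=\xi^{-2\mu}\sum_\beta(1\otimes k_\beta\Omega)\,\Theta_\beta(1\otimes v).$$
The operator $k_\beta\Omega$ acts on $V_{\mu+\beta}$ by $q^{C(\lambda)-C(\mu)-(\beta,\mu+2\rho)}$. Therefore $\Psi^{-1}\mm\Psi=\mxi\,\mx\,\mt\,\mxi^{-1}$, and the result follows.
\end{proof}

We call the diagonal entry at the lowest weight $w_0\lambda$ the {\em corner entry}. Let $\delta_\lambda\in B$ be the corner entry of $\my\mx$. The corner entries in Proposition \ref{identity} give
\begin{equation}\label{corner}
k_{-2w_0\lambda}=q^{(2\rho,\lambda)}\,\delta_\lambda\,t^{w_0\lambda}.
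\end{equation}
Thus $t^\mu$ is a central element of $H$ for $\mu$ dominant, and $\cK\subset\Fract H$. For $\lambda$ regular, the entries of $\mg$ adjacent to the corner are non-zero multiples of $e_i$ and $f_i$ by elements $k_\mu$. Hence $U\subset H[t^\mu\,;\,\mu\in\bP]$.

\subsection{The ring of fractions}

\begin{prop}\label{split}
The center of $D=\Fract U$ is $\cK^W$, and $D\otimes_{\cK^W}\cK=\Fract H$.
\end{prop}

\begin{proof}
Let $ab^{-1}$ be central, with $a,b\in U$. Then $aub=bua$ for all $u\in U$. The Verma module over the field $\K(\xi^\mu)$ is absolutely simple, so the density theorem gives $a=\zeta b$ on $M$ for some $\zeta\in\K(\xi^\mu)$. On the hypersurface $\xi^{\alpha_i}=\pm q_i^m$, with $m\ge0$, the Verma module contains a second one. Its highest weight is given by the substitution
$$\xi^\mu\mapsto\xi^\mu\,(\pm q_i\xi^{\alpha_i})^{-\langle\mu,\alpha_i^\vee\rangle}.$$
For each sign the union of these hypersurfaces is Zariski dense, so $\zeta$ is invariant under both substitutions. These generate the reflections of the $t^\mu$ and all sign changes of the $\xi^{\varpi_i}$. Hence $\zeta\in\cK^W$ and $ab^{-1}=\zeta$.

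It follows that $D\otimes_{\cK^W}\cK$ is simple, so it embeds in $\Fract H$ as a division subring $D'$. Take $\lambda$ regular and let $c\in\cK$ be the entry of $\mt$ at the highest weight. By Proposition \ref{identity} the matrix $\mg-c$ has a one-dimensional kernel, spanned by the first column of $\my$. The matrix has entries in $D'$ and this column begins with $1$, so the column has entries in $D'$. Thus $y_i\in D'$ for all $i$. Then $\mx\mt=\my^{-1}\mg\my$ has entries in $D'$, so $x_i\in D'$.
\end{proof}

\begin{lem}\label{torus}
If $D$ is quantum rational, it is the ring of fractions of a quantum torus $\T$ over $\cK^W$ of rank at most $2N$, whose parameters are powers of $q$. One may choose $\T$ so that every $k_\mu$ is a multiple of a monomial.
\end{lem}

\begin{proof}
Lemma \ref{homog} gives a chart $\cG$ over $\cK^W$ containing the $k_\mu$. The commutator pairing on $\cG/(\cK^W)^*$ is non-degenerate. Taking leading monomials in $\Fract H$, we see that it is $q$ raised to the pull-back of an integral alternating form on $\Z^{2N+n}$. By \eqref{corner} the exponents of the central elements $t^{\varpi_i}$ are independent, so this form has rank at most $2N$. Hence $\cG/(\cK^W)^*$ is free of rank at most $2N$.
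\end{proof}

\bigskip

\section{Specialization to a Root of Unity}

\subsection{Admissible valuations}
Let $R\subset\K$ be a finitely generated ring containing $1/30$, $q^{\pm1}$ and the inverses of $q_i^m-q_i^{-m}$ for $m\le3$. The $R$-spans $U_R$, $B_R$, $H_R$ of the ordered monomials are subalgebras, generated by the elements $e_i,f_i,x_i,y_i,k_\mu$ that they contain. Call a valuation ring $\cO$ of $\K$ {\em admissible} if it contains $R$ and the residue $\eps$ of $q$ has order $2\ell$, where $24$ divides $\ell$.

\begin{lem}\label{places}
Admissible valuation rings exist for every $R$.
\end{lem}

\begin{proof}
By Chevalley's extension theorem it suffices to map $R$ to a field so that $q$ acquires a given large order. If $q$ is transcendental, the map $\Spec(R\otimes\Q)\to\mathbb G_m$ defined by $q$ omits only finitely many points. If $q$ is algebraic, map $R$ into a ring of $S$-integers of a number field. By Schinzel's theorem \cite{Sc}, for every large $m$ there is a prime modulo which the image of $q$ has order exactly $m$. These primes are distinct, so almost all of them avoid $S$.
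\end{proof}

Fix an admissible $\cO$ with residue field $\bar\K$, and denote reduction by a bar. The algebra $\bar H$ has the filtration described in \S\ref{heis}, so it is a domain. The minimum of the valuations of the coefficients is therefore a valuation on $H$. It extends to $\Fract H$, with residue ring $\cD=\Fract\bar H$.

By enlarging $R$ we can make any finite set of non-zero elements of $\Fract H$ consist of units for every admissible $\cO$. We do so for $e_i$, $f_i$ and $\delta_{\varpi_i}$. By \eqref{corner} the residues of the $t^{\varpi_i}$ are then algebraically independent over $\bar B$. Thus $\cK$ has residue field $\bar\cK=\bar\K(t^\mu)$, and $W$ preserves its valuation.

\subsection{The center}
Set $\ell_\alpha=\ell/d_\alpha$. This is the order of $\eps_\alpha^2$ and is divisible by $4$. Put
$$\bP^*=\bigoplus_i\Z\,\ell_i\varpi_i,\qquad \bQ^*=\bigoplus_i\Z\,\ell_i\alpha_i\subset2\bP .$$
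Then $\eps^{(\mu,\ell_i\alpha_i)}=(-1)^{\langle\mu,\alpha_i^\vee\rangle}$ for $\mu\in\bP$. Moreover $(\beta,\beta')$, $(\beta,\beta)/2$ and $(2\rho,\beta)$ are divisible by $2\ell$ for $\beta,\beta'\in\bQ^*$.

Let $G^\vee$ be the split adjoint group over $\bar\K$ with roots $\ell_\alpha\alpha$. Let $T^\vee$ be its maximal torus and $N^\vee_\pm$ its standard unipotent subgroups. Its root lattice is $\bQ^*$ and its weight lattice is $\bP^*$. We recall two facts.

\smallskip
(F1) Every $G^\vee$-module is a module for the divided power form of $U$ at $\eps$. The element $e_\alpha^{(m)}$ acts as the divided power of order $m/\ell_\alpha$ of a root vector of $G^\vee$, and as zero if $\ell_\alpha\nmid m$. The same holds for $f_\alpha^{(m)}$. This is Lusztig's Frobenius map \cite[35.1.9, 41.1.9]{Lu}.

(F2) The elements $e_\alpha^{\ell_\alpha}$ and $f_\alpha^{\ell_\alpha}$ are killed by the skew derivations of $\bar U^+$ and $\bar U^-$. They commute with the elements of weight $\beta$ of these algebras up to the sign $\eps^{(\ell_\alpha\alpha,\beta)}$ \cite[\S 3]{DK}, \cite{Ta}.

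\smallskip
The proof of (F2) works in any characteristic. For simple $\alpha$, the defining relations show that these powers commute with the generators of $\bar U$ up to sign. The braid group action extends this to all $\alpha$, and the signs are read off from leading terms.

By (F2) and \eqref{boson}, the elements $x(f_\alpha)^{\ell_\alpha}$ and $y(e_\alpha)^{\ell_\alpha}$ generate a commutative polynomial ring $C\subset\bar B$ in $2N$ variables. The algebra $\bar B$ is free over $C$ of rank $r^2$, where $r=\prod_{\alpha>0}\ell_\alpha$. An element of $C$ of weight $\beta$ commutes with $\bar B$ in the same way as $k_\beta$ does. Conjugation by the $k_\mu$ defines a faithful action on $C$ of the group
$$\Sigma=\bP/2\bP=\Hom(\bQ^*,\pm1)\subset T^\vee .$$

\begin{prop}\label{center}
The division ring $\cD$ is finite over its center, which is the field $Z=\Fract(\bar\cK\otimes C)^\Sigma$.
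\end{prop}

\begin{proof}
The invariants of $\Sigma$ in $C$ have weights in $2\bQ^*$, so $Z$ is central. By \eqref{corner} we have $\cD=\bigoplus_{\mu\in\Sigma}\cD_0k_\mu$, where $\cD_0=\Fract(\bar\cK\otimes\bar B)$. Hence $\dim_Z\cD=(2^nr)^2$, and it is enough to show that $\cD$ has degree at least $2^nr$.

The quotient of $\bar U^-$ by the radical of the pairing is an absolutely simple $\bar B$-module. By \eqref{theta} it has dimension $r$, so $\cD_0$ has degree at least $r$. The elements $x_i^{\ell_i}k_{\ell_i\alpha_i}$ are central in $\cD_0$, and $\Sigma$ acts faithfully on them. The degree of the crossed product $\cD$ is therefore $2^n$ times that of $\cD_0$.
\end{proof}

Let $t\in T^\vee(\bar\cK)$ be the point with coordinates $t^\mu$, $\mu\in\bQ^*$.

\begin{prop}\label{classical}
One can identify $\Spec C$ with $N^\vee_-\times N^\vee_+$, with generic point $(n_-,n_+)$, so that the following hold.
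\begin{enumerate}
\item The coordinate of $n_+$ at the $i$-th simple root is a non-zero multiple of $x_i^{\ell_i}$.
\item The matrix entries of $g=n_-n_+t\,n_-^{-1}$ in any Weyl module of $G^\vee$ lie in the image of $U_R$ in $\cD$.
\item For $\lambda\in\bQ^*$ dominant, $\bar\delta_\lambda$ is the corner entry of $n_-n_+$ in the Weyl module of highest weight $\lambda$, and the corner entry of $g$ is $k_{-2w_0\lambda}$.
\end{enumerate}
\end{prop}

\begin{proof}
Give $V(\lambda)$ the lattice generated by the divided powers. By \eqref{theta}, $\mg$ has entries in $U_R$, while $\mx$ and $\my^{\pm1}$ have entries in $B_R$. We may thus reduce Proposition \ref{identity}. By (F1) the Weyl module of $G^\vee$ is a quotient of the reduction of $V(\lambda)$, and the identity passes to this quotient.

There the powers of $q$ in the definitions of $\mx$, $\my$ and $\mt$ become $1$, and so does $1\otimes k_{-\beta}$. Only the terms of \eqref{theta} with $m=j\ell_\alpha$ survive. Since $4\mid\ell_\alpha$, the scalar $(-1)^m\eps_\alpha^{-m(m-1)/2}(\eps_\alpha-\eps_\alpha^{-1})^m$ is the $j$-th power of a non-zero constant. So $\my$ and $\mx$ become ordered products of elements of the root subgroups of $G^\vee$. Their parameters are non-zero multiples of $y(e_\alpha)^{\ell_\alpha}$ and $x(f_\alpha)^{\ell_\alpha}$ respectively. Call these products $n_-$ and $n_+$. Then $\mg$ becomes $g$, and the assertions follow.
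\end{proof}

\subsection{The action of the Weyl group}
{\em From now on we assume that $D=\Fract U$ is quantum rational.} Let $\T$ be as in Lemma \ref{torus}, with generators $z_i$.

\begin{prop}\label{action}
For a suitable admissible $\cO$, the residues $\bar z_i$ generate a quantum torus $\bar\T$ over $\bar\cK$ with ring of fractions $\cD$. The action of $W$ on $\bar\cK$ extends to $\cD$, fixing the $\bar z_i$ and the image of $U_R$. Each $k_\mu$ is a multiple of a monomial of $\bar\T$.
\end{prop}

\begin{proof}
Write each of $e_i$, $f_i$, $k_{\varpi_i}$ as a quotient of two elements of $\T$, using a single monomial for $k_{\varpi_i}$. By Proposition \ref{split}, write each of $x_i$, $y_i$ as a quotient of two elements of $\T\otimes_{\cK^W}\cK$. Choose $R$ so that the $z_i$, all these numerators and denominators, and all their non-zero coefficients are units. Then choose $\cO$ by Lemma \ref{places}.

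Let $\bar\T$ be the abstract quantum torus over $\bar\cK$ with the reduced parameters. It maps to $\cD$, and its image generates $\cD$ as a division ring. The field $Z$ has transcendence degree $2N$ over $\bar\cK$, while $\bar\T$ is an affine PI domain of dimension at most $2N$. So the map is injective. Let $W$ act on the coefficients of $\bar\T$. The residues of $e_i$, $f_i$, $k_{\varpi_i}$ are quotients of elements with invariant coefficients, so they are fixed.
\end{proof}

The conjugacy class of $t$ over $\bar\cK$ is $G^\vee/T^\vee$, through $hT^\vee\mapsto hth^{-1}$. The map $(n_-,n_+)\mapsto g$ identifies $N^\vee_-\times N^\vee_+$ with the open set $N^\vee_-N^\vee_+T^\vee/T^\vee$. The complement of this set is a union of prime divisors $E_1,\dots,E_n$, where $E_j$ is the zero set of the $j$-th principal minor of $h$. Their classes form the basis $\ell_j\varpi_j$ of $\Pic(G^\vee/T^\vee)=\bP^*$.

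By Propositions \ref{classical} and \ref{action}, $W$ fixes $g$ and acts naturally on $t$. It therefore acts on $G^\vee/T^\vee$ by right translation combined with its action on scalars. In particular it acts on $\bP^*$ in the usual way, and $s_iE_j=E_j$ for $i\ne j$. If $h=n_-u$ with $u\in N^\vee_+$, then $n_+=utu^{-1}t^{-1}$, and $s_jE_j$ is defined by the vanishing of the $j$-th simple root coordinate of $u$. Hence
\begin{equation}\label{sjEj}
s_jE_j\cap(N^\vee_-\times N^\vee_+)=\{x_j^{\ell_j}=0\}.
\end{equation}

Let $X_0\subset G^\vee/T^\vee$ be the open set where the corner entries of $g$ do not vanish, and let $Y_0=X_0\cap(N^\vee_-\times N^\vee_+)$. The set $X_0$ is stable under $W$. It meets $s_jE_j$, which contains the origin, and so it meets $E_j$.

The corner entries of $n_-n_+$ are monomials in the $n$ fundamental corner minors. These minors have irreducible zero sets in $N^\vee_-\times N^\vee_+$. Indeed their zero sets in $G^\vee$ are translates of closures of Bruhat cells and are stable under $T^\vee$. It follows that $\Pic X_0=\bP^*$. It also follows that every unit on $Y_0$ has a power which is a scalar multiple of some $k_\mu$, and is therefore a unit on $X_0$.

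The group $\Sigma$ acts on $X_0$ by conjugation and commutes with $W$. A non-trivial element of $\Sigma$ changes the sign of at least two coordinates on $Y_0$. Since $E_j$ is conjugate under $W$ to a divisor of $Y_0$, the group acts freely in codimension one. Set
$$X=X_0/\Sigma,\qquad Y=Y_0/\Sigma,$$
and keep the name $E_j$ for the image of $E_j$. Both varieties have function field $Z$. The central localization $A=\bar\cK\bar H$ of $\bar H$ is finite over the normal ring $\bar\cK[Y]$, which is therefore its center.

\subsection{Two class groups}
Let $s$ be the degree of $\cD$. Define
$$\nu:\cD^*\to(Z^*/\bar\cK^*)\otimes\Q,\qquad\nu(a)=\tfrac1s\Nrd(a),$$
and let $\cN$ be its image. Let $\cZ=\nu(Z^*)$, and let $\cC$ be the image under $\nu$ of the non-zero rational functions on $X_0$ that are eigenvectors for $\Sigma$. Then $s\cN\subset\cZ\subset\cC\subset\cN$. The entries of $g$ adjacent to the corner are $W$-invariant eigenvectors, and they realize a generating set of characters of $\Sigma$. So $\cC/\cZ$ is generated by $W$-invariant elements.

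For a divisorial valuation $E$ of $Z$ over $\bar\cK$, define the positive integer $\kappa_E$ by $\ord_E(\cN)=\kappa_E^{-1}\Z$. It is constant on $W$-orbits. For a normal variety $Y'$ with function field $Z$ put
$$\Div^+Y'=\bigoplus_{E\subset Y'}\kappa_E^{-1}\Z\,E\ \supset\ \Div Y'.$$

\begin{lem}\label{orders}
Let $A'$ be $A$ or $\bar\T$, and let $Y'$ be the spectrum of its center.
\begin{enumerate}
\item For $0\neq a\in A'$, the module $A'_E/aA'_E$ has length $\kappa_E\ord_E\nu(a)$.
\item The divisor map $\cN\to\Div^+Y'$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
The algebra $A'$ is a maximal order and $G_0(A')$ is generated by $[A']$. For a quantum torus this is standard. For $\bar H$ it follows from the filtration by \cite[5.1.6, 12.6.13]{MR}, and both properties pass to central localizations.

Thus $A'_E$ is a maximal order over a discrete valuation ring. It is a principal ideal ring with a unique simple module, and $\ord_E\Nrd(a)$ is proportional to the length of $A'_E/aA'_E$ \cite[Ch.~5]{Re}. This gives (1).

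Let $\mathcal T$ be the category of finitely generated torsion $A'$-modules. In the localization sequence
$$K_1(\cD)\to K_0(\mathcal T)\to G_0(A')\to G_0(\cD)$$
the last map is bijective, so the first is surjective. For each $E$ there is a torsion module of length one at $E$ and zero at all other divisors. This gives (2).
\end{proof}

\begin{lem}\label{kappa}
We have $\kappa_{E_j}=\ell_j$.
\end{lem}

\begin{proof}
We may replace $E_j$ by $E=s_jE_j$. By \eqref{sjEj}, $\ord_E\nu(x_j)=1/\ell_j$. By Lemma \ref{orders}(1) it remains to show that $A_E/x_jA_E$ is simple.

The graded module associated with $\bar H/x_j\bar H$ is the quotient of a skew polynomial ring by one of its variables. This is a domain of Krull dimension $2N+n-1$. Hence every proper quotient of $\bar H/x_j\bar H$ has Krull dimension at most $2N+n-2$. Its support has codimension at least two, so it vanishes at $E$.
\end{proof}

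\begin{thm}\label{classes}
There are compatible exact sequences of $W$-modules
$$\cN\to\Div^+X\to\bP\to0,\qquad \cC\to\Div X\to\bP^*\to0,$$
in which $E_j$ has class $\ell_j\varpi_j$. The kernel $\cU$ of the map $\cN\to\Div^+X$ lies in the rational span of the $\nu(k_\mu)$.
\end{thm}

\begin{proof}
Divisors on $X$ are the same as $\Sigma$-invariant divisors on $X_0$. An invariant divisor on $Y_0$ is the divisor of a rational function on $N^\vee_-\times N^\vee_+$ prime to the corner minors. This function is unique up to a scalar, so it is an eigenvector. Hence $\cC\to\Div Y$ is surjective. So is $\cN\to\Div^+Y$, by Lemma \ref{orders}.

If an element of $\cN$ has no zeros or poles on $Y$, a multiple of it is the class of a unit on $Y_0$. It therefore lies in the span of the $\nu(k_\mu)$ and has order zero along each $E_j$. The two cokernels are thus free, with bases $\kappa_{E_j}^{-1}E_j$ and $E_j$ respectively. The equivariant map to $\Pic X_0\otimes\Q$ sends these bases to $\varpi_j$ and $\ell_j\varpi_j$, by Lemma \ref{kappa}.
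\end{proof}

\bigskip

\section{The Obstructions}

\subsection{Permutation resolutions}
Let $X'$ be the spectrum of the center of $\bar\T$. It is a split torus over $\bar\cK$ with $W$-invariant coordinates. As $X$ and $X'$ are birational, they share all but finitely many of their prime divisors. Choose a $W$-stable set $S$ of common divisors whose complements $S_1$ in $X$ and $S_2$ in $X'$ are finite. Shrink $S$ so that $E_j\in S_1$ for all $j$, and so that our invariant generators of $\cC/\cZ$ have order zero on $S$. Put
$$\cN_S=\{a\in\cN\mid\ord_Ea=0\text{ for all }E\in S\}/\cU .$$
Let $\cZ_S\subset\cC_S\subset\cN_S$ be the images of the corresponding subgroups of $\cZ$ and $\cC$. For a set $S'$ of divisors write $\Z S'$ and $\Z^+S'$ for the groups with bases $E$ and $\kappa_E^{-1}E$, $E\in S'$. For $S'=S_1,S_2$ these are permutation modules for $W$.

\begin{prop}\label{resol}
There are compatible exact sequences of $W$-modules
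\begin{gather}
0\to\cN_S\to\Z^+S_1\to\bP\to0,\qquad 0\to\cC_S\to\Z S_1\to\bP^*\to0,\label{one}\\
0\to\cN_0\to\cN_S\to\Z^+S_2\to0,\qquad 0\to\cZ_0\to\cZ_S\to\Z S_2\to0,\label{two}
\end{gather}
where $\cZ_0\subset\cN_0$ are lattices of the same rank with trivial action. In particular $\cN_S$ is a permutation module.
\end{prop}

\begin{proof}
The sequences \eqref{one} follow from Theorem \ref{classes}, since $S_1$ contains the $E_j$. The $k_\mu$ are units of $\bar\T$, so $\cU$ has zero divisor on $X'$ and the right-hand maps in \eqref{two} are defined. They are surjective by Lemma \ref{orders}(2) and because $X'$ is factorial.

If $a\in\cN$ has zero divisor on $X'$, then $sa$ is the class of a central monomial. Hence $\cN_0$ is finitely generated with trivial action, and $s\cN_0\subset\cZ_0$. It is torsion-free by \eqref{one}. Finally, $H^1(\Gamma,\Z)=0$ for every finite group $\Gamma$. By Shapiro's lemma, the first sequence in \eqref{two} splits.
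\end{proof}

\subsection{Branch points}

\begin{prop}\label{branch}
The Dynkin diagram of $\g$ has no subdiagram of type $D_4$.
\end{prop}

\begin{proof}
Suppose that it has one. Restriction to its coroots maps $\bP$ onto the weight lattice $\bP_4=\Z^4+\Z(\frac12,\frac12,\frac12,\frac12)$, and the kernel is fixed by $W(D_4)$. Let $\Gamma\cong(\Z/2)^2$ be the subgroup of $W(D_4)$ generated by
$$(a,b,c,d)\mapsto(-a,-b,c,d),\qquad(a,b,c,d)\mapsto(b,a,-c,-d).$$
The vectors $v_1=(1,1,0,0)$, $v_2=(1,-1,0,0)$ and $v_3=(0,0,1,1)$ are eigenvectors for the three non-trivial characters of $\Gamma$. The vectors $\frac12(v_i+v_j)$, $i<j$, span a module $I$ isomorphic to the augmentation ideal of $\Z\Gamma$. We have $\bP_4=I\oplus\Z(0,0,0,1)$. Since $H^1(\Gamma,I)=\Z/4$, the group $H^1(\Gamma,\bP_4)$ has an element of order four.

By \eqref{one}, the kernel $\cN'$ of $\Z^+S_1\to\bP_4$ is an extension of a trivial lattice by the permutation module $\cN_S$. This extension splits, as $H^1$ vanishes on permutation modules. For the same reason $H^1(\Gamma,\bP_4)$ embeds in $H^2(\Gamma,\cN')$. The latter is a sum of groups $\Hom(\Gamma',\Q/\Z)$ with $\Gamma'\subset\Gamma$, so it is killed by $2$. This is a contradiction.
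\end{proof}

\subsection{Multiple edges}

\begin{prop}\label{edge}
The Dynkin diagram of $\g$ has no multiple edge.
\end{prop}

\begin{proof}
Suppose that the vertices $i$ and $j$ are joined by an edge of multiplicity $d\in\{2,3\}$. The element $\sigma=s_is_j$ has order $2d$. Let $\Gamma_0$ be the group of order $d$ generated by $\sigma^2$. For a subgroup $\Gamma$ of $W$ and $m=1,2$, let $\pi_m(\Gamma)$ be the product of the $\kappa_E$ over a set of representatives of $S_m/\Gamma$.

The sequences \eqref{two} stay exact on taking $\Gamma$-invariants, so
$$[\cN_S^\Gamma:\cZ_S^\Gamma]=[\cN_0:\cZ_0]\,\pi_2(\Gamma).$$
The group $\cC_S/\cZ_S$ is generated by $W$-invariant elements, so $[\cC_S^\Gamma:\cZ_S^\Gamma]=[\cC_S:\cZ_S]$. Hence $[\cN_S^\Gamma:\cC_S^\Gamma]=c\,\pi_2(\Gamma)$, with $c$ independent of $\Gamma$.

The invariants of $\Gamma_0$ in $\bP$ and in $\bP^*$ have bases $\varpi_m$ and $\ell_m\varpi_m$, where $m\ne i,j$. These are the classes of the $\Gamma_0$-invariant divisors $\ell_m^{-1}E_m$ and $E_m$. So the sequences \eqref{one} stay exact on taking $\Gamma_0$-invariants. Comparing indices in \eqref{one}, first for the trivial group and then for $\Gamma_0$, gives
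$$\pi_1(1)=c\,\pi_2(1)\prod_m\ell_m,\qquad \pi_1(\Gamma_0)=c\,\pi_2(\Gamma_0)\prod_{m\ne i,j}\ell_m .$$
Therefore
\begin{equation}\label{square}
\ell_i\ell_j=\frac{\pi_1(1)/\pi_1(\Gamma_0)}{\pi_2(1)/\pi_2(\Gamma_0)} .
\end{equation}

Now $\pi_m(1)/\pi_m(\Gamma_0)$ is the product of the numbers $\kappa_E^{d-1}$ over the free $\Gamma_0$-orbits in $S_m$. If $d=3$, this is a square. If $d=2$, a point not fixed by $\sigma^2$ has an orbit of size four under $\sigma$. The free $\Gamma_0$-orbits then occur in pairs with the same $\kappa_E$, and the product is again a square. By \eqref{square}, $\ell_i\ell_j$ is the square of a rational number. But $\ell_i\ell_j=\ell^2/d$, a contradiction.
\end{proof}

\subsection{The main theorem}
A connected Dynkin diagram with no multiple edge and no subdiagram $D_4$ is of type $A$. We can now state our result.

\begin{thm}\label{main}
Let $\K$ be a field of characteristic zero and suppose that $q\in\K^*$ is not a root of unity. Let $\g$ be a semi-simple Lie algebra with a simple factor not of type $A$, and let $\bQ\subset\bL\subset\bP$. Then none of the following algebras has the same division ring of fractions as a quantum torus over an extension field of $\K$:
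\begin{enumerate}
\item $U_{q,\bL}(\g)$;
\item the tensor product of $U_{q,\bL}(\g)$ with any quantum torus over $\K$;
\item the multi-parameter double $D_{q,p}(\g)$, for any $p$.
\end{enumerate}
\end{thm}

\begin{proof}
Otherwise, by Proposition \ref{reduce}, $\Fract U$ is quantum rational after an extension of $\K$. Propositions \ref{branch} and \ref{edge} then show that every simple factor of $\g$ is of type $A$.
\end{proof}

Together with the positive results of \cite{FM,FH}, this shows that type $A$ is the only type in which the quantum Gelfand--Kirillov conjecture holds.

\begin{rem}
Proposition \ref{edge} depends on specializing $q$ so that $\bP^*$ is not a multiple of $\bP$. The reduction modulo a prime of a classical enveloping algebra offers no such choice, and our argument says nothing about the classical conjecture in types $C_n$ and $G_2$.
\end{rem}

\end{document}
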